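\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xican}{\xi_{\mathrm{can}}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{subthm}{Theorem}
\renewcommand{\thesubthm}{C\arabic{subthm}}

\title{Fixed-point-free monodromies, and traces of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every trace of a torus knot detects that knot, answering a question of Baldwin and Sivek. We also prove that a knot with a lens space surgery and the Alexander polynomial of a torus knot is that torus knot, up to mirror image. This establishes the Berge conjecture for the homology classes of duals of torus knots. The argument rests on the fact that the monodromy of an L-space knot has no fixed points. We use this to make the dual knot the only short Reeb orbit in the surgered manifold, and then cut a ribbon concordance out of a holomorphic sphere.
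\end{abstract}

\section{Introduction}

The \emph{$n$-trace} $X_n(K)$ of a knot $K\subset S^3$ is the smooth oriented 4-manifold obtained by attaching an $n$-framed 2-handle to $B^4$ along $K$. Its boundary is the Dehn surgery $S^3_n(K)$. Even for torus knots, the boundary need not determine the knot: $S^3_{21}(T(4,5))\cong S^3_{21}(T(2,11))$. Baldwin and Sivek \cite{BS} asked whether every trace detects each torus knot. We show that it does. Throughout, $\cong$ denotes orientation-preserving diffeomorphism.

\begin{mainthm}\label{thm:trace}
Let $T$ be a torus knot and let $n\in\ZZ$. If $X_n(K)\cong X_n(T)$, then $K=T$.
\end{mainthm}

For positive torus knots, the case $n\le0$ is proved in \cite{BS}, as is the case of $T(2,2g+1)$ with $n\ge4g$. Work on characterizing slopes covers the trefoil \cite{OStref} and all $n$ that are large compared with the genus \cite{NZ,McC}. The case of $T(2,5)$ follows from \cite{BS,FRW}. Our contribution is a uniform treatment of positive $n$.

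The same argument applies to lens space surgeries.

\begin{mainthm}\label{thm:lens}
Suppose that $K$ has a lens space surgery and has the Alexander polynomial of a nontrivial torus knot $T$. Then $K$ is $T$ or its mirror.
\end{mainthm}

An L-space surgery would not be enough here, since the $(2,3)$-cable of the trefoil is an L-space knot with the Alexander polynomial of $T(3,4)$. Write $K^*\subset S^3_n(K)$ for the \emph{dual knot}, the core of the surgery solid torus.

\begin{cor}\label{cor:berge}
Let $T$ be a nontrivial torus knot such that $S^3_p(T)$ is a lens space, where $p$ is a positive integer. If there is a diffeomorphism $S^3_p(K)\cong S^3_p(T)$ taking $[K^*]$ to $\pm[T^*]$, then $K=T$.
\end{cor}
\begin{proof}
The lens space and the class of the dual knot determine the Alexander polynomial \cite{Ras,Gre13}, so Theorem \ref{thm:lens} applies. Only positive torus knots have positive lens space surgeries.
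\end{proof}

Greene \cite{Gre13} proved that the dual of any integral lens space surgery is homologous to the dual of a Berge knot. The Berge conjecture asks that the knots themselves agree, and Corollary \ref{cor:berge} confirms this when the Berge knot is a torus knot. Baker \cite{Bak} proved the conjecture for $p\ge 4g-1$, which applies to $T(a,b)$ only if $(a-2)(b-2)\le4$. We do not settle the conjecture for the other Berge knots; see Remark \ref{rem:limit}.

Our starting point is the key idea of Reinoso's classification of genus-two L-space knots in the Poincar\'e sphere \cite{Rei}, which builds on \cite{BHS,FRW,GS,Ni}. The monodromy of an L-space knot is \emph{fixed-point-free} (FPF), and this can be enough to identify the knot. In \cite{Rei} the FPF condition is exploited by a case analysis of train track maps in genus two. Guo \cite{Guo} and Schmalian--Sivek \cite{SS} have recently applied it to lens space surgeries. We use it in arbitrary genus, by reading a fixed point as a short Reeb orbit. A holomorphic curve of small area must be asymptotic to a short orbit, and the FPF condition leaves only one candidate.

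Most of the paper is spent on the following statement.

\begin{mainthm}\label{thm:main}
Let $T=T(a,b)$ with $2\le a<b$, let $K$ be an L-space knot of the same genus $g$, and let $n\ne ab$ be a positive integer. Suppose that $f\colon S^3_n(K)\to S^3_n(T)$ is an orientation-preserving diffeomorphism and that either
\begin{enumerate}
\item[(i)] $f$ extends to a diffeomorphism of traces, or
\item[(ii)] $n\ge 2g-1$ and $f_*[K^*]=\pm[T^*]$.
\end{enumerate}
Then $K=T$.
\end{mainthm}

Theorems \ref{thm:trace} and \ref{thm:lens} are deduced from it in subsection \ref{sec:deduce}. Its proof is divided into Theorems \ref{thm:cap}, \ref{thm:ribbon} and \ref{thm:gordon}.

\subsection{Outline of the argument for Theorem \ref{thm:main}}

With one of its two orientations, $S^3_n(T)$ is the link $Y$ of a complex surface singularity. The minimal resolution $Z$ sits in a rational surface $P$, and the complement of $Z$ is essentially the trace of $T$. An exceptional curve of $P$ crosses $Y$ along $T^*$.

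We replace the trace of $T$ by the trace of $K$. In Theorem \ref{thm:cap}, we use the FPF monodromy to make the latter a symplectic cap on whose boundary $K^*$ is the only short Reeb orbit. The contact structure on the boundary is tight, and a characteristic class computation identifies it with that of the singularity. We can therefore glue the cap to $Z$.

The resulting closed symplectic manifold still contains a holomorphic sphere in the class of the exceptional curve. Near the exceptional divisor of $Z$, this sphere crosses $Y$ along $T^*$. After neck stretching, it enters the cap along a short orbit, which has to be $K^*$. By the maximum principle, the annulus in between is a ribbon concordance (Theorem \ref{thm:ribbon}). An argument of Gordon then identifies the two knots (Theorem \ref{thm:gordon}).

The cap is a version of Gay's symplectic 2-handle \cite{Gay}, described by symplectic cuts \cite{Ler} as in the theory of transverse surgery \cite{BE}. Closing up a filling and studying exceptional spheres goes back to McDuff \cite{McD}. See Golla--Starkston \cite{GoS} and Mark--Tosun \cite{MT} for related uses of surgeries on knots.

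\section{Background and setup for the proof of Theorem \ref{thm:main}}

\subsection{L-space knots and fixed points}

An \emph{L-space knot} is a knot in $S^3$ with a positive surgery to a Heegaard Floer L-space. A nontrivial L-space knot $K$ of genus $g$ is fibered, its open book supports the tight contact structure, and $\widehat{\mathit{HFK}}(K,g-1)$ has rank one \cite{OSlens,Ghi,Nifib,Hedpos,HW}. If $g=1$, it is the right-handed trefoil. If $n\ge2g$, then $S^3_n(K)$ is an L-space and $K^*$ is \emph{Floer simple}, meaning that its knot Floer homology has rank $n$ \cite{Hed,Ras}.

We need the FPF property in the following form.

\begin{thm}[\cite{Ni,GS,CC}]\label{thm:fpf}
Let $K$ be a nontrivial L-space knot, let $t\colon M\to\RR/\ZZ$ be the fibration of its exterior, and let $\rho\in(0,1)$ be irrational. There is a closed 2-form $\Omega$ on $M$, positive on the fibers, with the following properties.
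\begin{itemize}
\item The vector field $R$ defined by $\iota_R\Omega=0$ and $dt(R)=1$ has no closed orbit of period $1$, and all its closed orbits are nondegenerate.
\item Near $\partial M$ we have $\Omega=dr\wedge(dy-\rho\,dt)$. Here $r$ increases toward $\partial M$, the $t$-circles are meridians, and the $y$-circles are longitudes, with $y\in\RR/\ZZ$.
\end{itemize}
\end{thm}

Let us explain this formulation. By \cite[Theorem 1.2]{Ni}, the monodromy is freely isotopic to a map without fixed points. The map in that proof is the area-preserving perturbation of the Nielsen--Thurston form from \cite{CC}; see also \cite[\S2.2]{BS}. Its suspension is linear near $\partial M$, with rotation close to the fractional Dehn twist coefficient $c$. This number is not an integer because there are no fixed points. It is nonnegative by tightness and is less than $1$ \cite{KR}. We add a collar on which the rotation changes monotonically to $\rho$. The rotation stays in $(0,1)$, so no fixed points appear. A small generic area-preserving perturbation away from $\partial M$ gives nondegeneracy.

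\subsection{Theorems \ref{thm:trace} and \ref{thm:lens} from Theorem \ref{thm:main}}\label{sec:deduce}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Every slope characterizes the unknot \cite{Gab,KMOS}. After mirroring, we may therefore take $T=T(a,b)$ with $2\le a<b$. The case $n\le0$ is \cite[Theorem 1.5]{BS}. If $n>0$, then $K$ is an L-space knot of the same genus as $T$ by \cite[Theorem 1.3]{BS}, and Theorem \ref{thm:main} applies unless $n=ab$.

If $n=ab$, the surgery is a connected sum of lens spaces of orders $a$ and $b$. By \cite{Gre15}, $K$ is then $T(a,b)$, or an $(a,b)$- or $(b,a)$-cable of a nontrivial torus knot. The cables have larger genus than $T$.
\end{proof}

The torsion computation in the next proof follows Kadokami \cite{Kad}.

\begin{proof}[Proof of Theorem \ref{thm:lens}]
Torus knots are determined up to mirror image by their Alexander polynomials, so suppose that $K$ is not a torus knot. The surgery is integral \cite{CGLS}, and after mirroring its slope is $p>0$. Thus $K$ is an L-space knot of genus $g=(a-1)(b-1)/2\ge2$, where we take $T=T(a,b)$ with $2\le a<b$. The bound $2g-1\le p-\sqrt{3p+1}$ of \cite{Gre15} gives $p\ge2g+4$. Hence
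\begin{equation}\label{eq:pbig}
p>b+1\qquad\text{and}\qquad p>(ab+1)/2.
\end{equation}

Identify $H_1(S^3_p(K))$ with $\ZZ/p$ using the meridian $\mu$, which is homologous to $\pm K^*$. Orient the cores of the Heegaard solid tori so that their rational linking number is $1/p$, and let $i,j\in(\ZZ/p)^\times$ be their classes. Computing the Reidemeister torsion in two ways \cite{Tur} gives
\[
|\Delta_T(\zeta)|\,|\zeta^i-1|\,|\zeta^j-1|=|\zeta-1|^2
\]
for each $p$th root of unity $\zeta\ne1$. If a prime $q$ divided both $p$ and $a$, multiplying over the roots of order $q$ would give $b^{q-1}=1$. So $a$ is prime to $p$, and likewise so is $b$. The identity now reads
\[
|\zeta^{ab}-1|\,|\zeta^i-1|\,|\zeta^j-1|=|\zeta-1|\,|\zeta^a-1|\,|\zeta^b-1|.
\]
By Franz's independence lemma \cite{Tur}, the multisets $\{ab,i,j\}$ and $\{1,a,b\}$ agree in $(\ZZ/p)^\times/\pm1$. By \eqref{eq:pbig}, neither $a$ nor $b$ is $\pm1$ modulo $p$. Therefore $ab\equiv\pm1$, so that $p=ab\mp1$, and $\{i,j\}=\{a,b\}$ up to signs.

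Now $S^3_p(T)$ is also a lens space, and the same computation applies to it. The product $ij$ is the same for both knots, since the self-linking of $\mu$ depends only on $p$. So the two pairs $(i,j)$ agree up to order and a common sign. An oriented lens space with cores oriented in this way is determined by the ratio $j/i$. We obtain a diffeomorphism as in Theorem \ref{thm:main}(ii), and so $K=T$, a contradiction.
\end{proof}

\subsection{The rational surface}\label{sec:model}

From now on we use the hypotheses of Theorem \ref{thm:main}, and we assume $g\ge2$. For $n\ge2g-1$, hypothesis (i) implies (ii). We therefore use (ii) when $n\ge2g-1$ and (i) when $n\le2g-2$. Let $\eps=\pm1$ be the sign of $n-ab$, and set
\[
d=\begin{cases} n-2g&\text{if }\eps=+1,\\ 2g-2-n&\text{if }\eps=-1.\end{cases}
\]

We recall the standard algebraic model of the trace of $T$.
\begin{itemize}
\item If $\eps=+1$, blow up $\CP^2$ to obtain the minimal embedded resolution of $G=\{x^a=y^b\}$ at the origin, and consider the exceptional divisor. Let $H$ be the line at infinity.
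\item If $\eps=-1$, take the minimal resolution of the weighted projective plane $\mathbb P(b,a,1)$, and consider the divisor at infinity. Let $G$ be the closure of $\{x^a-y^b=1\}$, a smooth curve of genus $g$ and square $ab$.
\end{itemize}
In both cases the divisor is a chain of rational curves. One interior member has square $-1$ and the others have square at most $-2$. The curve $G$ meets the chain once, transversely, on the $(-1)$-curve. Blow up $|n-ab|$ more times, each time at the point where $G$ meets the divisor, and call the resulting surface $P$.

Let $E$ be the last exceptional curve, and let $\cC=\bigcup C_i$ be the rest of the divisor. Then $E$ meets $\cC$ once, transversely, on a component $C_0$. The configuration $\cC$ is negative definite; for $\eps=-1$ this follows from the Hodge index theorem, as $\cC$ misses $G$ and $G^2=n$. It is a chain if $|n-ab|=1$. Otherwise it is a star with three legs and central weight $-2$. The canonical class satisfies
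\[
k_i:=\kk_P\cdot C_i=-C_i^2-2\ge0.
\]

Contract $\cC$ to a normal singularity, and let $\phi$ be the pullback of the squared distance to the singular point in a local embedding. Let $Z$ be a small sublevel set of $\phi$. On $Z\setminus\cC$ the function $\phi$ is strictly plurisubharmonic and has no critical points. The complex tangencies on $Y=\partial Z$ form the \emph{canonical} contact structure $\xican$.

The complement $N_T=P\setminus\operatorname{int}Z$ is $X_n(T)$ if $\eps=-1$, and $(-X_n(T))\#\CP^2$ if $\eps=+1$. In particular $Y=\eps S^3_n(T)$. The cocore of the trace is $E\cap N_T$, so $T^*$ is a meridian of $C_0$. Let $F_T$ generate the second homology of the trace, with $F_T\cdot E=1$. Then
\begin{equation}\label{eq:model}
F_T^2=-\eps n,\qquad \kk_P\cdot F_T=d.
\end{equation}
For $\eps=-1$, this is the adjunction formula for $F_T=[G]$. For $\eps=+1$ we have $F_T=-\sum m_ie_i$, where the $e_i$ are the exceptional classes and the multiplicities satisfy $\sum m_i^2=n$ and $\sum m_i(m_i-1)=2g$.

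The whole construction is defined over $\RR$. Complex conjugation preserves $Z$ and $N_T$, and it reverses the coorientation of $\xican$.

\subsection{Contact and symplectic input}

For each integer vector $r$ with $|r_i|\le k_i$ and $r_i\equiv k_i\pmod2$, Legendrian surgery on the plumbing diagram gives a Stein structure on the smooth manifold $Z$ with $c_1(C_i)=r_i$. Call its boundary contact structure $\xi_r$.

\begin{thm}[\cite{Gir,Hon,Tos,LM}]\label{thm:tight}
Every tight positive contact structure on $Y$ is isotopic to exactly one $\xi_r$. Reversing the coorientation takes $\xi_r$ to $\xi_{-r}$.
\end{thm}

For a chain, this is the classification on lens spaces. For a star, $Y$ is a small Seifert manifold $M(-2;x_1,x_2,x_3)$, and negative definiteness says that $x_1+x_2+x_3<2$. In that case \cite[Theorem 1.1]{Tos} shows that the number of tight structures is the number of vectors $r$. By \cite{LM}, Stein structures on $Z$ with isotopic boundaries have the same $c_1$. This shows that the $\xi_r$ are distinct and gives the last assertion.

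\begin{thm}[\cite{Tau,LL95,LL01}]\label{thm:SW}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b^+=1$, $b_1=0$ and canonical class $\kk$. Let $J$ be tamed by $\omega$.
\begin{enumerate}
\item[(a)] If $E^2=\kk\cdot E=-1$, then $E$ or $\kk-E$ is represented by a $J$-holomorphic curve, possibly reducible and with multiplicities.
\item[(b)] If in addition $E$ is represented by a smoothly embedded sphere, then $E$ is represented by such a curve.
\item[(c)] If $A$ is represented by a smoothly embedded sphere, with $A^2\ge0$ and $\omega(A)>0$, then $A^2+\kk\cdot A\le-2$.
\end{enumerate}
\end{thm}

\section{A cap with one short Reeb orbit}

In this section we put a symplectic structure on the trace of $K$. The \emph{action} of a Reeb orbit is the integral of the contact form over it.

\begin{subthm}\label{thm:cap}
Let $N=X_n(K)$ if $\eps=-1$, and $N=(-X_n(K))\#\CP^2$ if $\eps=+1$. Then $N$ has a symplectic form $\omega$ with concave boundary $(\eps S^3_n(K),\lambda)$, where $\lambda$ is a nondegenerate contact form, such that the following hold.
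\begin{enumerate}
\item The cocore $D^*$ is a symplectic disk of area $1$, and its boundary $K^*$ is a Reeb orbit. If $\eps=+1$, the $\CP^2$ summand contains a symplectic line $H$.
\item The generator $F$ of the second homology of the trace with $F\cdot D^*=1$ satisfies $F^2=-\eps n$ and $\kk_N\cdot F=d$.
\item Let $\ell$ be the action of $K^*$ plus $1$. The only nonempty collection of closed Reeb orbits, counted with multiplicity, of total action at most $\ell$ is the single orbit $K^*$.
\item The contact structure $\ker\lambda$ is tight.
\end{enumerate}
\end{subthm}

\subsection{The construction}

Choose an irrational $\rho\in(0,1)$ with $n\rho<1/2$ if $\eps=-1$, and $n\rho>3/2$ if $\eps=+1$. Apply Theorem \ref{thm:fpf}, and form $\widehat M$ by extending the collar to all large $r$. Since $H^2(M;\RR)=0$, we can write $\Omega=d\alpha$. After shifting $r$ by a constant and changing $\alpha$ by a closed form, we have $\alpha=r(dy-\rho\,dt)$ on the collar. There $\alpha(R)=0$, so $B=\max|\alpha(R)|$ is finite.

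On $\widehat M\times\RR$, with last coordinate $s$, consider
\[
\omega=\Omega+ds\wedge dt,\qquad \Lambda_\sigma=\alpha+(s-\sigma)\,dt\qquad(\sigma\in\RR).
\]
The form $\omega$ is symplectic, and each $\Lambda_\sigma$ is a primitive of it. The associated Liouville field $V$ satisfies $ds(V)=\Lambda_\sigma(R)=\alpha(R)+s-\sigma$. This gives the following.

\begin{lem}\label{lem:level}
If $|s_0-\sigma|>B$, then $\Lambda_\sigma$ restricts to a contact form on $\{s=s_0\}$, and $V$ points in the direction of increasing $|s-\sigma|$. The Reeb field is a multiple of $R$, and an orbit of $R$ of period $j$ has action at least $j(|s_0-\sigma|-B)$.\qed
\end{lem}

Over the collar, put $u=s-\rho r$ and $v=r$. Then
\[
\Lambda_\sigma=(u-\sigma)\,dt+v\,dy,
\]
so $(u,v)$ is a moment map for the torus action. A symplectic cut along a line $u=\text{const}$ collapses meridians. A cut along a line $nu+v=\text{const}$ collapses curves of slope $n$. Two such lines meet in a smooth corner. The form $\Lambda_\sigma$ descends to a cut exactly when the line passes through $(\sigma,0)$.

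For $v_0$ large, consider the three points
\[
p^*=(-v_0/n,\ v_0),\qquad q=p^*+(-1,n),\qquad p=q+(0,\eps)
\]
of the $(u,v)$-plane, and let $u_0=-v_0/n-1$. Since $s=u+\rho v$, each of
\[
s(p^*)=v_0(\rho-1/n),\qquad s(q)-s(p^*)=n\rho-1,\qquad s(p)-s(q)=\eps\rho
\]
has sign $\eps$. Take the part of $\widehat M\times\RR$ where $s$ lies between $s(p^*)$ and $s(p)$. Over the collar, cut it down to
\[
\eps(nu+v)\ge0,\qquad u\ge u_0,
\]
and call the result $W$. The segments $p^*q$ and $qp$ correspond to symplectic disks $D^*$ and $D$, which meet once positively. The disk $D^*$ has area $1$.

The level $s=s(p)$ is $S^3$, and $D$ meets it in $K$. The level $s=s(p^*)$ is $n$-surgery on $K$, and $D^*$ meets it in $K^*$. So $W$ is the 2-handle cobordism, with core $D$ and cocore $D^*$.

On the level $s(p^*)$ use the form $\lambda=\Lambda_0$. For large $v_0$, Lemma \ref{lem:level} shows that this boundary is concave. The contact orientation makes it $\eps S^3_n(K)$.

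On the level $s(p)$ use $\Lambda_{u_0}$. Here $s(p)-u_0=\rho(v_0+n+\eps)>B$, so this boundary is concave if $\eps=-1$ and convex if $\eps=+1$. Its contact structure is supported by the open book of $K$, and is therefore standard. We can thus identify this boundary with that of a star-shaped domain in $\RR^4$. If $\eps=-1$, glue in the domain. If $\eps=+1$, glue on its complement in a large $\CP^2$. This defines $N$.

\subsection{Proof of Theorem \ref{thm:cap}}

\begin{proof}
Part (1) holds by construction. The class $F$ is obtained by closing up $D$ with a Seifert surface. The binding $K$ has self-linking number $2g-1$, so the relative adjunction formula for $D$ gives
\[
c_1(F)=1+F^2+\eps(2g-1)=-d.
\]
This proves (2).

For (3), the action of $K^*$ is $|u(p^*)|=v_0/n$, so $\ell=v_0/n+1$. Its iterates are nondegenerate because $\rho$ is irrational. Every other closed Reeb orbit is an orbit of $R$. \emph{Since the monodromy is FPF, such an orbit has period at least two.} By Lemma \ref{lem:level}, its action is at least
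\[
2\big(|s(p^*)|-B\big)=2|n\rho-1|\,\frac{v_0}{n}-2B.
\]
As $|n\rho-1|>1/2$, this exceeds $\ell$ for large $v_0$. So does twice the action of $K^*$.

For (4), the form $\lambda$ is supported by the rational open book with binding $K^*$. Hence $\ker\lambda$ depends, up to isotopy, only on $K$, $n$ and $\eps$ \cite{BEV}. Its Heegaard Floer contact invariant is the image of the bottom generator of the knot Floer filtration \cite[Theorem 1]{HP}. If $n\ge2g$, then $K^*$ is Floer simple for either orientation of the ambient manifold, so the invariant is nonzero. This covers $\eps=+1$, because then $n>ab>2g$.

For $\eps=-1$, the construction makes sense for every $n\ge1$, and we argue by downward induction on $n$. For $n\ge2g$ the ambient manifold is an L-space, so the invariant remains nonzero in $\mathit{HF}^+$. It is then nonzero in monopole Floer homology \cite{CGH,TauV}.

To pass from $n+1$ to $n$, take $\rho<1/(n+1)$ and $0\ll v_0<v_1<v_2$. Cut $\widehat M\times\RR$ down to
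\[
(n+1)u+v\le0,\qquad nu+v\le v_1/(n+1).
\]
The two lines meet in a smooth corner at height $v_1$. Keep the part between the level of $s$ through the boundary point at height $v_0$ and the level through the boundary point at height $v_2$. By Lemma \ref{lem:level}, this is a strong symplectic cobordism with concave end $-S^3_{n+1}(K)$ and convex end $-S^3_n(K)$, each carrying the structure above. The induced map takes the monopole contact invariant of the convex end to that of the concave end \cite{Ech}. So nonvanishing for $n+1$ implies nonvanishing for $n$, and a contact structure with nonzero invariant is tight.
\end{proof}

\section{The exceptional sphere}

Call a smooth annulus in $Y\times[0,1]$ a \emph{ribbon concordance} from its bottom boundary to its top boundary if the height function on it is Morse with no interior local maxima. Use $f$ to identify $\eps S^3_n(K)$ with $Y$. The goal of this section is:

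\begin{subthm}\label{thm:ribbon}
After possibly composing $f$ with complex conjugation, there is a ribbon concordance in $Y\times[0,1]$ from $T^*$ to $K^*$.
\end{subthm}

Composing with complex conjugation preserves hypotheses (i) and (ii).

\subsection{Closing up the cap}

\begin{lem}\label{lem:can}
After possibly composing $f$ with complex conjugation, $\ker\lambda$ is isotopic to $\xican$.
\end{lem}
\begin{proof}
By Theorems \ref{thm:cap}(4) and \ref{thm:tight}, $\ker\lambda$ is isotopic to some $\xi_r$. Gluing the corresponding Stein filling to $N$ gives a closed symplectic manifold with the same Euler characteristic and signature as $P$. The square of its canonical class, which is $2\chi+3\sigma$, therefore equals $\kk_P^2$.

Over $\QQ$, both squares split into a contribution from the cap and a contribution from $Z$. The contributions of the caps agree, by \eqref{eq:model} and Theorem \ref{thm:cap}(2). If $Q$ is the intersection matrix of $\cC$, it follows that
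\[
r^{\mathsf T}Q^{-1}r=k^{\mathsf T}Q^{-1}k.
\]
All entries of $Q^{-1}$ are negative, since $\cC$ is connected and negative definite. As $|r_i|\le k_i$, the equality forces $r=\pm k$.

The structure $\xican$ is tight, so it too is some $\xi_{r'}$. Computing its $d_3$-invariant from the resolution and from the Stein filling gives the same equality for $r'$, so $r'=\pm k$. By Theorem \ref{thm:tight}, $\ker\lambda$ is isotopic to $\xican$ with one of its two coorientations. Complex conjugation exchanges these.
\end{proof}

We may now assume that $\ker\lambda=\xican$. Attach a collar $[0,\infty)\times Y$ to $Z$, with coordinate $\tau$. Extend the complex structure of $Z$ to an almost complex structure $J$ for which each level is $J$-convex, with complex tangencies $\xican$. We can arrange that for large $\tau$ it is cylindrical and adapted to $\lambda$.

Extend $\phi$ as a sufficiently convex increasing function of $\tau$. Then $-d(d\phi\circ J)$ tames $J$ away from $\cC$ \cite[Lemma 2.7]{CE}. Add a small multiple of a closed $(1,1)$-form that is supported near $\cC$ and positive along it. Such a form is provided by the curvature of a relatively ample divisor supported on $\cC$. The sum is a symplectic form taming $J$, and after rescaling it glues to $N$.

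We obtain a closed symplectic manifold $X=Z\cup_YN$. Extend $J$ compatibly over $N$, making $H$ holomorphic if $\eps=+1$. Let $J_L$ be the result of inserting a cylindrical neck of length $L$ along $\partial N$. Each $J_L$ is tamed by a symplectic form in the same deformation class. The function $\phi$ extends over the neck, and it remains strictly plurisubharmonic without critical points away from $\cC$.

\subsection{The canonical class}

Since $H_2(Y)=0$, a class in $H_2(X)$ is a pair of relative classes in $N$ and $Z$ with opposite boundaries. The hypothesis on $f$ therefore gives an isometry $\Phi\colon H_2(X)\to H_2(P)$ that is the identity on $H_2(Z)$, fixes $H$, and sends $F$ to $\delta F_T$ for some $\delta=\pm1$. When $n\le2g-2$, we take $\Phi$ to be induced by the diffeomorphism $X\cong P$ coming from (i). In all cases $b^+(X)=1$ and $b_1(X)=0$.

\begin{lem}\label{lem:sign}
We have $\delta=1$ and $\Phi(\kk_X)=\kk_P$.
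\end{lem}
\begin{proof}
The two canonical classes agree on $\cC$ and on $H$, and $\kk_X\cdot F=d=\kk_P\cdot F_T$. So it is enough to exclude $\delta=-1$. In that case
\[
\kk_P-\Phi(\kk_X)=\frac{2d}{F_T^2}\,F_T.
\]
Both classes are characteristic and $F_T\cdot E=1$, so $n$ divides $d$. If $n\ge2g-1$, this contradicts $0<|d|<n$.

Suppose then that $n\le2g-2$, so that $\eps=-1$ and $d\ge0$. Let $A$ be a smooth fiber of a ruling of $P$. Then $A^2=0$ and $\kk_P\cdot A=-2$, and $A\cdot F_T>0$ by the Hodge index theorem. The class $A'=-\Phi^{-1}(A)$ is represented by a smooth sphere, and $A'\cdot F>0$. We have $F^2>0$ and $\omega(F)=n\ell>0$, so the light cone lemma gives $\omega(A')>0$. But
\[
\kk_X\cdot A'=2+\frac{2d}{n}\,A\cdot F_T>0,
\]
which contradicts Theorem \ref{thm:SW}(c).
\end{proof}

From now on we also write $E$ for $\Phi^{-1}(E)$. Thus
\[
E^2=\kk_X\cdot E=-1,\qquad E\cdot F=E\cdot C_0=1,\qquad E\cdot C_i=0\quad(i\neq0),
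\]
and $E\cdot H=0$ if $\eps=+1$.

\subsection{Finding the sphere and stretching the neck}

Let $C$ be a closed $J_L$-holomorphic curve, with $C\cdot H=0$ if $\eps=+1$. Its part in $N$ represents $(C\cdot F)[D^*]$ in $H_2(N,\partial N)$. The pair $(\omega,\lambda)$ defines a relative cohomology class, which takes the value $\ell$ on $D^*$. Hence
\begin{equation}\label{eq:area}
\int_{C\cap N}\omega+\int_{C\cap\partial N}\lambda=\ell\,(C\cdot F).
\end{equation}
Here we move $\partial N$ slightly along the Liouville flow if it is not transverse to $C$, and we orient $C\cap\partial N$ as the boundary of the part of $C$ outside $N$. Both terms on the left are nonnegative, the second because $J_L$ is cylindrical there.

An irreducible curve that misses the interior of $N$ lies in $\cC$, by the maximum principle for $\phi$. So \eqref{eq:area} shows that
\begin{equation}\label{eq:pos}
C\cdot F\ge1\quad\text{if such a curve $C$ is irreducible and not contained in }\cC.
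\end{equation}

\begin{prop}\label{prop:sphere}
For every $L$, the class $E$ is represented by an embedded $J_L$-holomorphic sphere $E_L$. It meets $\cC$ exactly once, transversely, on $C_0$.
\end{prop}
\begin{proof}
We first find some $J_L$-holomorphic curve in the class $E$. If $n\le2g-2$, use Theorem \ref{thm:SW}(b). Otherwise, by Theorem \ref{thm:SW}(a), it is enough to show that $\kk_X-E$ has no holomorphic representative. If $\eps=+1$, this holds because $(\kk_X-E)\cdot H=-3$, while $H$ is holomorphic with positive square. If $\eps=-1$, it holds by \eqref{eq:pos}, because $(\kk_X-E)\cdot F=2g-3-n<0$.

If $\eps=+1$, each component of a curve in the class $E$ has zero intersection with $H$, by positivity of intersections. In either case, \eqref{eq:pos} and $E\cdot F=1$ show that exactly one component $E_L$ lies outside $\cC$, and that it has multiplicity one. Write $E=E_L+\Gamma$, where $\Gamma$ is a nonnegative combination of the $C_i$. The adjunction inequality gives
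\[
-2\le E_L^2+\kk_X\cdot E_L=-2-2E\cdot\Gamma+\Gamma^2-\kk_X\cdot\Gamma.
\]
We have $E\cdot\Gamma\ge0$ and $\kk_X\cdot\Gamma\ge0$, and $\Gamma^2<0$ unless $\Gamma=0$. So $\Gamma=0$ and equality holds, which means that $E_L$ is an embedded sphere. The last assertion follows from positivity of intersections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ribbon}]
Let $L\to\infty$. By the compactness theorem of \cite{BEHWZ,CM}, a subsequence of the $E_L$ converges to a holomorphic building. Its top level lies in the completion of $N$. It has at least one negative end, because every $E_L$ meets both $N$ and $\cC$.

The part of this top level in $N$ represents $[D^*]$. As in \eqref{eq:area}, Stokes' theorem shows that the total action of its negative ends is at most $\ell$. By Theorem \ref{thm:cap}(3), there is exactly one end, and it is asymptotic to the simple orbit $K^*$. Fix a level of the neck far down this end. For large $L$, the sphere $E_L$ meets this level transversely in a single circle that is $C^1$-close to $K^*$, and hence isotopic to it. This circle bounds a disk $\Delta\subset E_L$ on the side of $Z$.

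Near $\cC$, the structure $J_L$ is the original complex structure, and $\Delta$ is a smooth complex curve transverse to $C_0$. For small $\eta>0$, the set $\Delta\cap\{\phi\le\eta\}$ is therefore a disk bounded by a meridian of $C_0$, that is, by $T^*$.

The rest of $\Delta$ is an annulus. It lies in the region between two levels of $\phi$, which is a product $Y\times[0,1]$. The restriction of $\phi$ to the annulus is strictly subharmonic. After a $C^2$-small perturbation, it is Morse with no interior local maxima.
\end{proof}

\section{From ribbon concordance to isotopy}

It remains to compare the two exteriors. The argument is Gordon's \cite[\S3]{Gor}. We include it because our concordance does not lie in $S^3\times[0,1]$.

\begin{subthm}\label{thm:gordon}
Let $K_0,K_1\subset Y$ be knots whose exteriors $M_0,M_1$ are the exteriors of fibered knots in $S^3$ of the same genus $g\ge1$. If there is a ribbon concordance from $K_0$ to $K_1$, then $\pi_1(M_0)$ and $\pi_1(M_1)$ are isomorphic.
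\end{subthm}
\begin{proof}
Let $V$ be the exterior of the annulus. By Mayer--Vietoris, $H_*(V,M_i)=0$ for $i=0,1$. Since the concordance is ribbon, $V$ is built from $M_0\times[0,1]$ with 1- and 2-handles, in equal numbers. Dually, it is built from $M_1\times[0,1]$ with 2- and 3-handles. So $\pi_1(M_1)\to\pi_1(V)$ is onto.

Pass to the infinite cyclic covers. The rational chain complex of $(\widetilde V,\widetilde M_0)$ is a single square matrix over $\QQ[t^{\pm1}]$, which is invertible at $t=1$ and hence injective. So $H_2(\widetilde V,\widetilde M_0;\QQ)=0$. Since $\widetilde M_0$ is homotopy equivalent to a fiber, it follows that
\[
H_2(\widetilde V;\QQ)=0,\qquad\dim H_1(\widetilde V;\QQ)\ge2g.
\]

The group $\pi_1(\widetilde M_1)$ is free of rank $2g$ and surjects onto $\pi_1(\widetilde V)$. This surjection is therefore an isomorphism on rational $H_1$, and it is onto on rational $H_2$. By Stallings' theorem \cite{Sta}, its kernel lies in every term of the rational lower central series. In a free group these terms have trivial intersection. Hence $\pi_1(M_1)\to\pi_1(V)$ is an isomorphism.

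As $M_1$ is aspherical, $V$ retracts onto $M_1$ by a map extending the projection of the lateral boundary $T^2\times[0,1]$ onto $\partial M_1$. Its restriction $M_0\to M_1$ is a homeomorphism on the boundary. It therefore has degree $\pm1$ and is onto on $\pi_1$. It is then an isomorphism on $H_1=\ZZ$, and it maps one commutator subgroup onto the other. Both of these are free of rank $2g$, so the Hopf property shows that the map is an isomorphism on $\pi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $g=1$, both knots are the right-handed trefoil. Otherwise, Theorems \ref{thm:ribbon} and \ref{thm:gordon} show that $K$ and $T$ have isomorphic groups. A knot whose group has nontrivial center is a torus knot, and the group determines it up to mirror image \cite{BZ}. Since $K$ has a positive L-space surgery, $K=T$.
\end{proof}

\begin{rem}
The FPF condition is what controls the slopes $0<n<ab$. For these, an orbit of period one would have action about $(1-n\rho)v_0/n$, less than that of $K^*$, and the sphere could enter the cap along it. For $n>ab$ one could instead make such orbits long by taking $\rho>2/n$.
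\end{rem}

\begin{rem}\label{rem:limit}
The cap of Theorem \ref{thm:cap} exists for every nontrivial L-space knot. The torus knot is used to identify the contact structure as $\xican$, and to know that $E$ meets $\cC$ only once. For other Berge knots there is no reason for both facts to hold, and the argument does not identify the bottom of the concordance.
\end{rem}

\end{document}
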